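\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[A multidimensional $L^2$ theorem]{Absolutely continuous spectrum of
multidimensional Schr\"odinger operators under $L^2$ conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a multidimensional version of the Deift--Killip theorem. In dimensions
two and three, a bounded potential $V$ that tends to zero preserves the a.c.
spectrum if Simon's $L^2$ condition holds for $V$ and its angular gradient, or if
it holds for $|x|^{1/2}V$. Every $V\in L^2(\R^2)$ preserves the a.c. spectrum.
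The main tool works in all dimensions. It bounds the spectral density at positive
energies from below in terms of the Green's function at three negative energies.
\end{abstract}
\vspace{1cm}

Let $V$ be real and
\begin{equation}
H=-\Delta+V,\qquad x\in\R^d .
\end{equation}
For $d=1$, Deift and Killip \cite{dk} showed that the absolutely continuous
(a.c.) spectrum survives whenever $V\in L^2$. Simon \cite{simon} proposed an
extension to $d\ge2$.

{\bf Conjecture.} The a.c. spectrum of $H$ has infinite multiplicity on $\R^+$ if
\begin{equation}\label{simon}
\int_{\R^d}\frac{V^2(x)}{1+|x|^{d-1}}\,dx<\infty .
\end{equation}

Becker and Yang \cite{by} recently disproved it for all $d\ge 2$, even with an
extra factor $|x|^\sigma$, $\sigma<1/3$, under the integral. This leaves the
question of which $L^2$ theorem is true.

The known positive results (see the survey \cite{survey}) are of three kinds.
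Some need bounds that are uniform in the angle. Denisov \cite{den} treated
$V=\dv Q$ with $|Q|+|V|=O(|x|^{-1/2-\eps})$, and later \cite{den2} replaced the
power by summability of dyadic suprema. Perelman \cite{per} treated potentials
that are $O(|x|^{-1/2-\eps})$ together with their angular gradient. Other results
allow integral conditions, but they need control of the negative spectrum
\cite{lns} or hold only for almost every coupling constant \cite{saf}. Finally,
Cook's method \cite{rs} applies when (\ref{simon}) holds with an extra factor
$|x|^\sigma$, $\sigma>1$.

We prove a theorem with integral conditions, for a fixed coupling constant and
with no hypothesis on eigenvalues. For $d=2,3$ it says the following. Let
$V=V_1+V_2+\dv Q$, where $V$ is bounded and $V_1,V_2,Q$ are bounded and tend to
zero. If
\begin{equation}\label{cond23}
\int_{|x|>1}\left(\frac{V_1^2+|\nabla_\omega V_1|^2+|Q|^2}{|x|^{d-1}}
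+\frac{V_2^2+|Q|^4}{|x|^{d-2}}\right)dx<\infty ,
\end{equation}
then the conclusion of Simon's conjecture holds. Here $\nabla_\omega$ is the
gradient in $\omega=x/|x|$. Thus (\ref{simon}) is repaired by one angular
derivative, or by one power of $|x|$. For $d\ge4$ we prove the same with
$L^{d-1}$ norms on spheres in place of $L^2$ norms (theorem \ref{main}). The
theorem contains the results on the a.c. spectrum from \cite{den} and \cite{per}.
It also shows that every $V\in L^2(\R^2)$ preserves the a.c. spectrum. As far as
we know, the plane was the only dimension in which this was open for bounded
$V\in L^2$.

The introduction explains where (\ref{cond23}) comes from. In the second section
we estimate the Green's function, first at negative and then at complex energies.
The third section contains a general criterion for the a.c. spectrum and the main
theorem. Applications are collected in the last section.

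We write $\Sigma$ for the unit sphere, $x=r\omega$, $F_r(\omega)=F(r\omega)$ and
$B_R=\{|x|<R\}$. The norm in $L^q(\Sigma)$ is $\|\cdot\|_q$, and $\av_\Theta$ is
the mean value over $\Theta$. The kernel of $(-\Delta-k^2)^{-1}$, $\Im k>0$, is
$G_k(|x-y|)$. Throughout, $d\ge2$ and
\[
p=\max(2,d-1).
\]

\section{Introduction}

Let $\kappa>0$. We call $V$ {\it admissible} for $\kappa$ if it is bounded, has
compact support, vanishes on $B_2$, and $H\ge-\kappa^2/2$. Take such a $V$, a
compactly supported $f\in L^2$, and $k$ with $\Im k>0$, $|k|\ge\kappa$. The
function $u=(H-k^2)^{-1}f$ equals $G_k*(f-Vu)$. So, uniformly in $\theta\in\Sigma$,
\begin{equation}\label{far}
u(r\theta)=G_k(r)\big(A_f(\theta,k)+o(1)\big),\quad
\partial_ru(r\theta)=G_k(r)\big(ikA_f(\theta,k)+o(1)\big)
\end{equation}
as $r\to\infty$, with the amplitude
$A_f(\theta,k)=\int e^{-ik\langle\theta,y\rangle}(f-Vu)\,dy$. For $k=i\kappa$,
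\[
A_f(\theta,i\kappa)=\int f\psi\,dx,\qquad
\psi(x,\theta)=e^{\kappa\langle\theta,x\rangle}
-(H+\kappa^2)^{-1}\big(Ve^{\kappa\langle\theta,\cdot\rangle}\big).
\]
The operator $(H+\kappa^2)^{-1}$ preserves positivity, so $\psi\ge0$. Since
$(H+\kappa^2)\psi=0$, Harnack's inequality gives $\psi>0$. Put
\[
m(x)=e^{-\kappa\langle\theta,x\rangle}\psi(x,\theta),\qquad
a(\theta,\kappa)=m(0).
\]
Then $m\to1$ and $\nabla m\to0$ uniformly at infinity. The number
$a(\theta,\kappa)$ is the limit of $(H+\kappa^2)^{-1}(r\theta,0)/G_{i\kappa}(r)$
as $r\to\infty$.

Let $\vartheta$ be the angle between $\omega$ and $\theta$. Define
\[
\eta=r(1-\cos\vartheta),\quad
\rho(x)=G_{i\kappa}(r)e^{\kappa\langle\theta,x\rangle},\quad
b=2\kappa\theta-\nabla\log\rho=\kappa\theta+\gamma(r)\omega ,
\]
where $\gamma=-G_{i\kappa}'/G_{i\kappa}>0$. We write
$b_\omega=\langle b,\omega\rangle$. Then $\dv(\rho b)=\delta_0$, and so
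$\int_{|x|=r}\rho\, b_\omega=1$. For $r\ge1$,
\begin{equation}\label{rho}
\rho\asymp r^{-(d-1)/2}e^{-\kappa\eta},\qquad \gamma=\kappa+O(1/r),\qquad
\int_{|x|=r}\rho=\frac1{2\kappa}+O(1/r).
\end{equation}
The equation for $m$ reads
\begin{equation}\label{eqm}
-\dv(\rho\nabla m)-\rho\langle b,\nabla m\rangle+\rho Vm=0 .
\end{equation}

{\bf Proposition.} {\it Let $\Lambda(\theta,\kappa)=\int\rho V\,dx$. For
admissible $V$,}
\begin{equation}\label{ident}
\log a(\theta,\kappa)=-\Lambda(\theta,\kappa)+\int\rho\,|\nabla\log m|^2dx .
\end{equation}

Proof. By (\ref{eqm}), the function $g=\log m$ satisfies
\begin{equation}\label{eqg}
\rho V=\dv(\rho\nabla g)+\rho\langle b,\nabla g\rangle+\rho|\nabla g|^2 .
\end{equation}
Integrate this and use $\dv(\rho b)=\delta_0$. $\blacksquare$

The term $-\Lambda$ is the far-field limit of the linear expression suggested in
\cite[Section 4]{den} as the leading part of the phase of the Green's function.
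We will show that under (\ref{cond23}) it is indeed correct up to a bounded error,
in most directions. The weight $\rho$ lives in a paraboloid of angular width
$r^{-1/2}$. A potential of size $\eps/r$ that oscillates on this angular scale in
a dyadic shell contributes at least about $\eps^2$ to the last term of
(\ref{ident}); see Example 3. It contributes $\eps^2$ to (\ref{cond23}), but only
$\eps^2/r$ to (\ref{simon}).

It remains to pass from negative to positive energies. Trace formulas do this at
the price of a sum over all negative eigenvalues, and we have no control of that
sum. We work instead in a half-annulus $\kappa_0<|k|<\kappa_2$, which contains no
poles. On its two arcs, we bound the amplitude at $k$ by the amplitude at $i|k|$.

\section{Asymptotics of the Green's function}

Fix $\kappa$ and $\theta$. Constants may depend on $\kappa$ and $d$. For $r\ge2$,
let $\nu=\nu_r$ be the probability measure on the cap $\{\vartheta\le1\}$ with
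density proportional to $e^{-\kappa\eta}$. Put
\[
\cE(v)=r^{-2}\int|\nabla_\omega v|^2d\nu .
\]

\begin{lemma}\label{poinc}
If $\int v\,d\nu=0$, then $\int(r^{-1}+\vartheta^2)v^2d\nu\le C\cE(v)$.
\end{lemma}

Proof. Project the cap onto the plane orthogonal to $\theta$. Its image is a ball
on which $h=1-\cos\vartheta$ is uniformly convex. The surface measure and the
gradient change by bounded factors. The Brascamp--Lieb inequality \cite{bl}
therefore gives $\int v^2d\nu\le Cr\cE(v)$. Next, the field
$v^2e^{-\kappa rh}\nabla_\omega h$ has nonnegative flux through the boundary of
the cap. Hence
\[
\kappa r\int|\nabla_\omega h|^2v^2d\nu\le
\int\big(v^2\Delta_\omega h+2v\langle\nabla_\omega v,\nabla_\omega h\rangle\big)d\nu .
\]
Since $|\nabla_\omega h|\asymp\vartheta$, Cauchy--Schwarz finishes the proof.
$\blacksquare$

The letter $s$ will run over $1,1/2,1/4,\dots$. Let $S_r=\{s:rs^2\ge1\}$ and
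$s_r=\min S_r$, so that $rs_r^2<4$. Split the cap into the sets
\[
\Gamma_{s_r}=\{\vartheta\le s_r\},\qquad
\Gamma_s=\{s/2<\vartheta\le s\}\quad(s>s_r).
\]
On $\Gamma_s$ we have $1+\eta\asymp rs^2$. Write $[F]_s$ for the mean of $F_r$
over $\{\vartheta\le s\}$. For $F\ge0$ and $s\in S_r$,
\begin{equation}\label{gauss}
\int_{\Gamma_s}F_r\,d\nu\le C(rs^2)^{-3}[F]_s .
\end{equation}

\begin{definition}\label{good}
Let $V=U_1+U_2+\dv Q$ be bounded. Assume that $U_1,U_2,Q$ have compact support,
vanish on $B_2$, and $|U_1|+|U_2|+|Q|\le\eps$. Put
\[
W=|U_2|+|Q|^2,\qquad e(r,s)=r\,[W^p]_s^{2/p}.
\]
The direction $\theta$ is {\it $\eps$-good} for $V$ if there are functions $q(r)$
and $\beta(r)$ such that
\begin{gather}
|q(r)|\le\beta(r),\qquad |U_1(x)-q(r)|\le\beta(r)(1+\eta)r^{-1/2},\label{g1}\\
\sum_{s\in S_r}\frac{e(r,s)+[\,|Q|^2]_s}{rs^2}\le\beta^2(r),\label{g2}\\
\int\beta^2dr\le\eps,\qquad \sup_s\int e(r,s)\,dr\le\eps .\label{g3}
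\end{gather}
\end{definition}

The next theorem is in the spirit of the Hartman--Wintner theorem \cite{hw} on
$L^2$ perturbations of ordinary differential equations.

\begin{theorem}\label{neg}
There are $\eps_0,C>0$, depending only on $\kappa$ and $d$, with the following
property. If $\theta$ is $\eps$-good for $V$ and $\eps\le\eps_0$, then $V$ is
admissible for $\kappa$ and
\begin{equation}\label{negest}
0\le\log a(\theta,\kappa)+\Lambda(\theta,\kappa)\le C\eps,\qquad
\sup_{B_1}\Big|\frac{m}{a}-1\Big|\le C\sqrt\eps .
\end{equation}
\end{theorem}

Proof. Integration by parts gives $H\ge-\eps-\eps^2$, so $V$ is admissible. We may
assume that $q$ and $\beta$ vanish for $r<2$ and for large $r$.

{\it Step 1. An energy inequality.} Let $\chi$ be a bounded Lipschitz function
that vanishes on $B_2$. Assume that it has a limit $\chi_\infty$ as $r\to\infty$,
uniformly for $\omega$ near $\theta$. Put $u=e^\chi m$. Multiplying (\ref{eqm}) by
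$e^{2\chi}m$ and integrating over $B_T$, we get
\[
\frac{a^2}2+\int_{B_T}\rho\Big(|\nabla u|^2+
\big(V+\langle b,\nabla\chi\rangle-|\nabla\chi|^2\big)u^2\Big)
=\int_{|x|=T}\rho\Big(\frac{b_\omega u^2}2+e^{2\chi}m\,\partial_rm\Big).
\]
By (\ref{rho}), the right side tends to $e^{2\chi_\infty}/2$. Integrate the term
with $\dv Q$ by parts and use $2|u\langle Q,\nabla u\rangle|\le
\frac14|\nabla u|^2+4|Q|^2u^2$. This gives
\begin{equation}\label{energy}
\frac{a^2}2+\int_{B_T}\rho\, I\,dx\le\frac{e^{2\chi_\infty}}2+o(1),\qquad T\to\infty,
\end{equation}
where
\begin{gather*}
I=\tfrac34|\nabla u|^2+\big(V^\sharp+\langle b,\nabla\chi\rangle
-|\nabla\chi|^2\big)u^2,\\
V^\sharp=U_1+U_2-4|Q|^2-\langle Q,\nabla\log\rho\rangle .
\end{gather*}
We will find $\chi$ with $\chi_\infty=-\Lambda+O(\eps)$ and
$\int_{B_T}\rho I\ge-C\eps a^2$.

{\it Step 2. The linear part.} On the cap, $b_\omega\ge\kappa/2$. On $\Gamma_s$,
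we have $b_\omega=2\kappa+O(s^2)$ and $|\nabla\log\rho|\le Cs$. Define a radial
function $\chi_0$, equal to zero for $r\le2$, and a function $U$ by
\[
\chi_0'(r)=-\frac{\int V^\sharp d\nu}{\int b_\omega\,d\nu},\qquad
U=V^\sharp+b_\omega\chi_0' .
\]
Then $\int U\,d\nu=0$ and $|\chi_0'|+|U|\le C\eps$. The part of the sphere
$|x|=r$ outside the cap has $\rho$-mass $O(e^{-cr})$. Therefore
\begin{equation}\label{chi0}
\chi_0(\infty)=-\int\rho V^\sharp+O(\eps)=-\Lambda+4\int\rho|Q|^2+O(\eps)
=-\Lambda+O(\eps).
\end{equation}
The last step uses (\ref{gauss}), (\ref{g2}) and (\ref{g3}).

By (\ref{g1}), $|V^\sharp-q|\le C(W+s|Q|+\beta\sqrt r\,s^2)$ on $\Gamma_s$. So
(\ref{gauss}) and (\ref{g2}) give $\int(V^\sharp-q)^2d\nu\le C\beta^2/r$. Also
$\int b_\omega d\nu=2\kappa+O(1/r)$. It follows that
$|2\kappa\chi_0'+q|\le C\beta r^{-1/2}$ and $|\chi_0'|\le C\beta$. Consequently,
\begin{equation}\label{U}
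|U|\le C\big(W+s|Q|+\beta\sqrt r\,s^2\big)\ \text{ on }\Gamma_s,\qquad
\int U^2d\nu\le C\beta^2/r .
\end{equation}

{\it Step 3. An estimate on one cap.} Put
\[
n_0(r)=\min(\eps,\beta^2),\qquad
d_s(r)=\min\big(\eps,\;rs^2(e(r,s)+\beta^2)\big)\quad(s\in S_r),
\]
and $d_s(r)=0$ for $s\notin S_r$. We claim that, with $\cE=\cE(u_r)$,
\begin{equation}\label{cap}
\Big|\int Uu^2d\nu\Big|\le\frac14\cE+Cn_0\int u^2d\nu
+C\sum_{s>s_r}d_s\int_{\Gamma_s}u^2d\nu .
\end{equation}
Write $u=\bar u+v$, where $\bar u=\int u\,d\nu$. Then
$\int Uu^2d\nu=2\bar u\int Uv\,d\nu+\int Uv^2d\nu$. Let $t>0$ be small. By
(\ref{U}) and lemma \ref{poinc}, the first term is at most
$t\cE+C_t\beta^2\int u^2d\nu$ in modulus. It is also at most
$C\eps\int u^2d\nu$. So it is at most $t\cE+C_tn_0\int u^2d\nu$.

For the second term, let
$\cE_s=\int_{\Gamma_s}(r^{-2}|\nabla_\omega v|^2+s^2v^2)d\nu$. Lemma \ref{poinc}
gives $\sum_s\cE_s\le C\cE$. Let $z=v\,(d\nu/d\omega)^{1/2}$. With norms in
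$L^2(\Gamma_s,d\omega)$,
\[
\|\nabla_\omega z\|+s^{-1}\|z\|\le Cr\cE_s^{1/2},
\]
because $|\nabla_\omega\eta|\le rs$ and $s^{-1}\le rs$. Since $p\ge d-1$, the
space $W^{1,1}(\Gamma_s)$ embeds into $L^{p'}(\Gamma_s)$. Apply the rescaled
embedding to $z^2$ and use H\"older's inequality:
\[
\int_{\Gamma_s}Wv^2d\nu\le Cs\,[W^p]_s^{1/p}\|z\|
\big(\|\nabla_\omega z\|+s^{-1}\|z\|\big)
\le C\big(rs^2e(r,s)\big)^{1/2}\|z\|\,\cE_s^{1/2}.
\]
By (\ref{U}), $|U|\le ts^2+C_t(W+\beta^2rs^2)$ on $\Gamma_s$. Combining the last
two bounds with $|U|\le C\eps$, we get
\[
\int_{\Gamma_s}|U|v^2d\nu\le2t\cE_s+C_td_s\int_{\Gamma_s}v^2d\nu .
\]
Now use $v^2\le2u^2+2\int u^2d\nu$. By (\ref{gauss}) and (\ref{g2}), both
$d_{s_r}$ and $\sum_sd_s\nu(\Gamma_s)$ are at most $Cn_0$. Taking $t$ small, we
obtain (\ref{cap}).

{\it Step 4. The weight.} Fix a nonnegative $\zeta\in C_0^\infty(1/4,3/2)$ that
equals $1$ on $[1/2,1]$. Let
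\[
P_s(r)=\int_0^rd_s(r')dr',\qquad \Psi=\sum_s\zeta(\vartheta/s)P_s(r).
\]
Only finitely many $P_s$ are nonzero. So $\Psi$ is bounded and vanishes for
$\omega$ near $\theta$. We have $0\le\partial_r\Psi\le C\eps$, and
$\partial_r\Psi\ge d_s$ on $\Gamma_s$ for $s>s_r$. By (\ref{g3}),
$P_s(r)\le2\eps rs^2$. Hence $r^{-1}|\nabla_\omega\Psi|\le C\eps\vartheta$. Put
\[
Z=\vartheta r^{-1}|\nabla_\omega\Psi|\le C\eps\vartheta^2,\qquad
n_1(r)=\int Z\,d\nu\le C\eps .
\]
By lemma \ref{poinc},
\begin{equation}\label{Z}
\int Zu^2d\nu\le C\eps\cE+2n_1\int u^2d\nu .
\end{equation}
Next, $n_1(r)\le Cr^{-1}\sum_sP_s(r)(rs^2)^{-2}$. Changing the order of
integration and using (\ref{g2}), (\ref{g3}), we find
\[
\int n_1dr\le C\sum_s\int\frac{d_s(r)}{(rs^2)^2}\,dr
\le C\int\sum_{s\in S_r}\frac{e(r,s)+\beta^2}{rs^2}\,dr\le C\eps .
\]
Let $n=n_0+n_1$. For a large constant $K$, take
\[
\chi=\chi_0+K\Psi+K^2\int_0^rn(r')dr' .
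\]
By (\ref{chi0}), $\chi_\infty=-\Lambda+O(K^2\eps)$. On the cap,
\begin{gather*}
V^\sharp+\langle b,\nabla\chi\rangle\ge
U+\frac\kappa2\big(K\partial_r\Psi+K^2n\big)-\kappa KZ,\\
|\nabla\chi|^2\le Cn_0+C_K\eps\,(\partial_r\Psi+n+Z).
\end{gather*}
Together with (\ref{cap}) and (\ref{Z}), this gives
\begin{multline*}
\int I\,d\nu\ge\Big(\frac12-C_K\eps\Big)\cE
+\Big(\frac{\kappa K}2-C-C_K\eps\Big)\int u^2\partial_r\Psi\,d\nu\\
+\Big(\frac{\kappa K^2}2-C-2\kappa K-C_K\eps\Big)n\int u^2d\nu .
\end{multline*}
Fix $K$ large and then $\eps_0$ small. We get $\int I\,d\nu\ge0$ for a.e. $r\ge2$.

{\it Step 5. Conclusion.} In $B_2$ we have $I=\frac34|\nabla u|^2$. In the
remaining region $\vartheta>1$, we have $I\ge\frac34|\nabla u|^2-C\eps u^2$. Along
a ray in that region, the weight $w=\rho r^{d-1}$ satisfies
$\int_r^\infty w\le Cw(r)$ for $r\ge1$. Integration by parts then gives
\[
\int_1^Twu^2dr\le C\int_1^Tw(\partial_ru)^2dr+Cu^2(\omega).
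\]
In $B_2$, the function $u=m$ is a positive solution of
$\Delta m+2\kappa\langle\theta,\nabla m\rangle=0$. So $u\le Ca$ on $B_{3/2}$ by
Harnack's inequality. Thus $\int_{B_T}\rho I\ge-C\eps a^2$, and (\ref{energy})
yields $\log a\le-\Lambda+C\eps$.

Now (\ref{ident}) gives the lower bound in (\ref{negest}), and also
$\int\rho|\nabla\log m|^2\le C\eps$. Therefore
$\|\nabla(m/a)\|_{L^2(B_{3/2})}\le C\sqrt\eps$. Interior estimates give the second
bound in (\ref{negest}). $\blacksquare$

We now introduce the potentials for which most directions are good.

\begin{definition}\label{class}
We say that $V\in\mathcal K$ if $V=V_1+V_2+\dv Q$, where $V_1,V_2,Q,\dv Q$ are
real and bounded, $V_1,V_2,Q$ tend to zero at infinity, and
\begin{equation}\label{cond}
\int_1^\infty\Big(\|V_{1,r}\|_p^2+\|\nabla_\omega V_{1,r}\|_p^2
+r\|V_{2,r}\|_p^2+\|Q_r\|_2^2+r\big\||Q_r|^2\big\|_p^2\Big)dr<\infty .
\end{equation}
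\end{definition}

For $d=2,3$ this is (\ref{cond23}). Given $R_0\ge2$ and $R>R_0+1$, take a smooth
radial $\xi$ with $0\le\xi\le1$ and $|\nabla\xi|\le2$. Let it equal $1$ for
$R_0+1\le r\le R$ and vanish outside $R_0\le r\le R+1$. The truncations
\[
V^{R_0,R}=\xi(V_1+V_2)+\dv(\xi Q)
\]
are uniformly bounded. We use the same inner cutoff for all $R$.

\begin{lemma}\label{most}
Let $V\in\mathcal K$ and $\eps>0$. There are sets $\Theta(R_0)\subset\Sigma$ such
that $|\Sigma\setminus\Theta(R_0)|\to0$ as $R_0\to\infty$, and each
$\theta\in\Theta(R_0)$ is $\eps$-good for all $V^{R_0,R}$.
\end{lemma}

Proof. Let $h=r^{-1/2}$. Let $U_1(r\omega)$ be the mean of $V_{1,r}$ over the cap
with center $\omega$ and radius $h$. Put $U_2=V_2+V_1-U_1$. Both functions tend to
zero. Since $\|V_{1,r}-U_{1,r}\|_p\le Ch\|\nabla_\omega V_{1,r}\|_p$, we have
$\int r\|W_r\|_p^2dr<\infty$.

Let $M$ be the Hardy--Littlewood maximal operator on $\Sigma$, and let
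\[
g(r,\cdot)=\big(M|\nabla_\omega V_{1,r}|^{p/2}\big)^{2/p}.
\]
Then $\|g(r,\cdot)\|_p\le C\|\nabla_\omega V_{1,r}\|_p$. Put $\delta=\vartheta+h$.
For $t\le4\delta$, take the caps of radii $t$ and $2t$ centered at $\omega$, or at
$\theta$. By Poincar\'e's inequality, the means of $V_{1,r}$ over them differ by
at most
\[
Ct(\delta/t)^{2(d-1)/p}g(r,\theta)\le C\delta^2t^{-1}g(r,\theta).
\]
Sum this over $t=h,2h,4h,\dots$, and compare both chains with one cap of radius
comparable to $\delta$. We get
\[
|U_1(r\omega)-U_1(r\theta)|\le C\delta^2h^{-1}g(r,\theta)
\le C(1+\eta)r^{-1/2}g(r,\theta).
\]
So (\ref{g1}) and (\ref{g2}) hold with $q=U_1(r\theta)$ and
\[
\beta^2(r,\theta)=q^2+Cg^2+\sum_{s\in S_r}\frac{e(r,s)+[\,|Q|^2]_s}{rs^2}.
\]
By H\"older's inequality and Fubini's theorem,
$\int_\Sigma e(r,s)d\theta\le Cr\|W_r\|_p^2$. Also
$\sum_{s\in S_r}(rs^2)^{-1}\le2$. Hence $\int_\Sigma\int_2^\infty\beta^2drd\theta<\infty$,
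and $\int_{R_0}^\infty\beta^2dr\to0$ in measure.

It remains to show that $\sup_s\int_{R_0}^\infty e(r,s)dr\to0$ in measure. For
$p=2$, this supremum is bounded by the maximal function of
$\int_{R_0}^\infty rW_r^2dr$, and we use the weak type $(1,1)$ estimate. For
$p>2$, it is bounded by $\int_{R_0}^\infty r(MW_r^p)^{2/p}dr$. Here we use
Kolmogorov's inequality $\int_\Sigma(MF)^{2/p}\le C\|F\|_1^{2/p}$.

Multiplying $U_1,U_2,Q,q$ by $\xi$ preserves all these bounds, with $\beta$
replaced by zero for $r<R_0$. $\blacksquare$

The linear term $\Lambda$ need not stay bounded as $R\to\infty$. However, its
divergent part is proportional to $1/\kappa$.

\begin{lemma}\label{linear}
Let $V\in\mathcal K$ and $\kappa,\kappa'>0$. For the potentials $V^{R_0,R}$, the
functions $\kappa\Lambda(\cdot,\kappa)-\kappa'\Lambda(\cdot,\kappa')$ are bounded
in $L^2(\Sigma)$ uniformly in $R_0$ and $R$.
\end{lemma}

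Proof. We omit the factor $\xi$. Put
$(T_rF)(\theta)=2\kappa r^{d-1}\int_\Sigma\rho(r\omega)F(\omega)d\omega$. On the
spherical harmonics with $-\Delta_\omega Y=\lambda Y$, the operator $T_r$ is
multiplication by a number $t_r(\lambda)$, and $|t_r|\le C$. By Bernstein's
inequality, the normalized zonal harmonic is $1+O(\lambda\vartheta^2)$. So
(\ref{rho}) gives $|t_r-1|\le C(1+\lambda)/r$. The Laplacian of the kernel of
$T_r$ has $L^1$ norm $O(r)$, so also $|t_r|\le Cr/(1+\lambda)$. If $T_r',t_r'$
correspond to $\kappa'$, we conclude that
\[
|t_r-t_r'|\le C\min\Big(\frac{1+\lambda}r,\frac r{1+\lambda}\Big),\qquad
\int_2^\infty|t_r-t_r'|^2r^{-j}dr\le C(1+\lambda)^{1-j}
\]
for $j=0,1,2$. By Cauchy--Schwarz and Parseval,
\[
\Big\|\int_2^\infty(T_r-T_r')F_r\,dr\Big\|_2^2\le
C\int_2^\infty r^j\|F_r\|^2_{H^{1-j}(\Sigma)}dr .
\]
Apply this to $V_1$ with $j=0$ and to $V_2$ with $j=1$. The tangential part
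$Q^{\tan}$ of $Q$ contributes $r^{-1}\dv_\omega Q^{\tan}$ to the potential, and
here we take $j=2$. The radial part contributes
$-\int\langle Q,\omega\rangle\partial_r\rho\,dx$ to $\Lambda$. Since
$|\partial_r\rho|\le C(1+\eta)\rho/r$, the $L^2(\Sigma)$ norm of this term is at
most $C\int_2^\infty r^{-1}\|Q_r\|_2dr<\infty$. $\blacksquare$

We turn to complex energies. The next estimate holds for every admissible
potential, and its constant does not depend on the potential. The weight in the
proof is built from two positive solutions, as in Agmon's theory
\cite{agmon,dfp}. Rotating a real weight by a complex phase is a device familiar
from heat kernel bounds for complex time \cite{davies}.

\begin{theorem}\label{complex}
Let $V$ be admissible for $\kappa$, let $k=\kappa e^{i\alpha}$ with
$0<\alpha<\pi$, and let $f\in L^2(B_1)$. Then
\begin{equation}\label{key}
\int_\Sigma|A_f(\theta,k)|^2\,a(\theta,\kappa)^{-2\sin\alpha}\,d\theta
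\le\frac{C(\kappa,d)}{\sin\alpha}\,\|f\|^2_{L^2}.
\end{equation}
\end{theorem}

Proof. Consider the positive functions
\[
h(x)=\int_\Sigma\frac{\psi(x,\theta)}{a(\theta,\kappa)}\,d\theta,\qquad
g=(H+\kappa^2)^{-1}1_{B_1}.
\]
We have $(H+\kappa^2)h=0$ and $h(0)=|\Sigma|$. As $V=0$ in $B_2$, Harnack's
inequality and the maximum principle give $h\le C$ and $g\ge c>0$ on $B_1$. By
Laplace's method,
\[
h(r\theta)=\Big(\frac{2\pi}{\kappa r}\Big)^{(d-1)/2}e^{\kappa r}
\big(a(\theta,\kappa)^{-1}+o(1)\big),\qquad \partial_r\log h\to\kappa .
\]
The mean value property gives $\int_{B_1}\psi=c_1a$ with $c_1=c_1(\kappa,d)$. So,
by (\ref{far}), $g(r\theta)=G_{i\kappa}(r)(c_1a+o(1))$ and
$\partial_r\log g\to-\kappa$. Put
\[
\phi=\tfrac12\log(h/g),\qquad \Phi=\sqrt{hg}.
\]
Then $\phi\le C$ on $B_1$. As $r\to\infty$,
\begin{equation}\label{phi}
\phi=\kappa r-\log a(\theta,\kappa)+c_2(\kappa,d)+o(1),\quad
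\partial_r\phi\to\kappa,\quad \partial_r\log\Phi\to0 .
\end{equation}
A direct calculation shows that
\begin{equation}\label{hardy}
V+\kappa^2-|\nabla\phi|^2=\frac{\Delta\Phi}{\Phi}+\frac{1_{B_1}}{2g}
\ge\frac{\Delta\Phi}\Phi .
\end{equation}

Let $u=(H-k^2)^{-1}f$, $\lambda=e^{i\alpha}$ and $w=e^{-i\lambda\phi}u$. Then
\[
(-\Delta+V)w-i\lambda\big(2\langle\nabla\phi,\nabla w\rangle+w\Delta\phi\big)
-\lambda^2\big(\kappa^2-|\nabla\phi|^2\big)w=e^{-i\lambda\phi}f .
\]
By (\ref{far}) and (\ref{phi}), $w=O(r^{-(d-1)/2})$ and
$\partial_rw=o(r^{-(d-1)/2})$. Multiply the equation by $\bar\lambda\bar w$,
integrate over $B_T$, and take the imaginary part. We get
\begin{multline*}
\sin\alpha\int_{B_T}\Big(|\nabla w|^2+(V+\kappa^2-|\nabla\phi|^2)|w|^2\Big)
+\int_{|x|=T}|w|^2\partial_r\phi\\
\le\int e^{2\phi\sin\alpha}|fu|+o(1).
\end{multline*}
By (\ref{hardy}), the first integral is at least
\[
\int_{B_T}|\nabla w-w\nabla\log\Phi|^2+\int_{|x|=T}|w|^2\partial_r\log\Phi\ \ge\ o(1).
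\]
Since $|w|=e^{\phi\sin\alpha}|u|$, the limit of the second integral is at least
$c(\kappa,d)$ times the left side of (\ref{key}). The right side is at most
$C\|f\|_{L^2}\|u\|_{L^2}+o(1)$. Finally, $H\ge-\kappa^2/2$, so the distance from
$k^2$ to the spectrum is at least $c\kappa^2\sin\alpha$. This proves (\ref{key}).
$\blacksquare$

\section{Absolutely continuous spectrum}

Fix $0<\kappa_0<\kappa_1<\kappa_2$ and consider the half-annulus
\[
\Pi=\{k:\ \kappa_0<|k|<\kappa_2,\ \Im k>0\}.
\]
Take real $f_1,\dots,f_N\in L^2(B_1)$, and let $\mu$ be their $N\times N$ matrix
spectral measure with respect to $H$. If $V$ is admissible for $\kappa_0$, the
following facts are standard (see \cite{yaf} and \cite[Section 3]{den}).
\begin{itemize}
\item $A_f(\theta,k)$ is analytic in $k\in\Pi$ and continuous on
$\Sigma\times\overline\Pi$.
\item For real $k\ne0$,
\begin{equation}\label{factor}
\mu'_{il}(k^2)=\frac{|k|^{d-2}}{2(2\pi)^d}\int_\Sigma
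A_{f_i}(\theta,k)\overline{A_{f_l}(\theta,k)}\,d\theta .
\end{equation}
\end{itemize}
Let $\tau_0,\tau_2$ be the numbers for which
$\tau_0y(\kappa_0)+\tau_2y(\kappa_2)=y(\kappa_1)$ holds both for $y(\kappa)=\kappa$
and for $y(\kappa)=1/\kappa$. Define
\[
D(\theta)=\tau_0\log a(\theta,\kappa_0)+\tau_2\log a(\theta,\kappa_2)
-\log a(\theta,\kappa_1).
\]

The following criterion involves only positive solutions at three negative
energies. Its proof uses harmonic measure as in \cite{killip,den}, and
semicontinuity of the entropy as in \cite{ks}. We write
$\log^-t=\max(-\log t,0)$.

\begin{theorem}\label{crit}
Let $V^{(n)}$ be uniformly bounded potentials, admissible for $\kappa_0$, that
converge to $V$ a.e. Let $\Theta_1,\dots,\Theta_N\subset\Sigma$ have positive
measure. Assume that
\begin{itemize}
\item[(i)] $\sup_n\int_{\Theta_j}D^{(n)}(\theta)d\theta<\infty$ for each $j$;
\item[(ii)] there is $c>0$ such that, for all $n$ and all $\theta_j\in\Theta_j$,
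\[
\Big|\det\Big[A^{(n)}_{f_i}(\theta_j,i\kappa_1)\big/a^{(n)}(\theta_j,\kappa_1)
\Big]_{i,j=1}^N\Big|\ge c .
\]
\end{itemize}
Then the spectral measure $\mu$ of $-\Delta+V$ satisfies
\begin{equation}\label{szego}
\int_J\log^-\det\mu'(E)\,dE<\infty
\end{equation}
for every compact interval $J\subset(\kappa_0^2,\kappa_2^2)$. In particular, the
a.c. spectrum has multiplicity at least $N$ a.e. on $(\kappa_0^2,\kappa_2^2)$.
For $N=1$ and $f_1=1_{B_1}$, condition {\rm(ii)} always holds.
\end{theorem}

Proof. The last statement is the mean value property. Now fix $n$ and omit it from
the notation. The constants below do not depend on $n$. Put
\[
L(k)=\av_{\Theta_1\times\dots\times\Theta_N}
\log\big|\det[A_{f_i}(\theta_j,k)]\big|,\qquad
\ell(\kappa)=\sum_j\av_{\Theta_j}\log a(\theta,\kappa).
\]
Let $\Omega$ be the harmonic measure of $\Pi$ at $i\kappa_1$. Its density with
respect to arc length is bounded, and it is bounded below away from the corners.
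By subharmonicity,
\begin{equation}\label{sub}
L(i\kappa_1)\le\int_{\partial\Pi}L\,d\Omega .
\end{equation}
By (ii), $L(i\kappa_1)\ge\ell(\kappa_1)-C$.

On the two arcs, apply Hadamard's inequality to the determinant, and then use
Jensen's inequality and theorem \ref{complex}. This gives
\[
L(k)\le\frac{\Im k}{|k|}\,\ell(|k|)+\frac N2\log\frac{|k|}{\Im k}+C .
\]
The logarithm is integrable with respect to $\Omega$. Choose $y(\kappa)=
c_1\kappa+c_2/\kappa$ that agrees with $\ell$ at $\kappa_0$ and $\kappa_2$. The
function
\[
Y(k)=\frac{\Im k}{|k|}\,y(|k|)=\Im\Big(c_1k-\frac{c_2}k\Big)
\]
is harmonic and vanishes on the real axis. So the arcs contribute at most
\[
Y(i\kappa_1)+C=\tau_0\ell(\kappa_0)+\tau_2\ell(\kappa_2)+C
\]
to the right side of (\ref{sub}).

On the real part of $\partial\Pi$, we use the identity
\[
\int_{\Sigma^N}\big|\det[A_{f_i}(\theta_j,k)]\big|^2d\theta_1\dots d\theta_N
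=N!\,\det\Big[\int_\Sigma A_{f_i}\overline{A_{f_l}}\,d\theta\Big].
\]
With (\ref{factor}) and Jensen's inequality, it gives
$L(k)\le\frac12\log\det\mu'(k^2)+C$. Substituting all these bounds in (\ref{sub}),
we obtain
\begin{equation}\label{sumrule}
\frac12\int_{\partial\Pi\cap\R}\log\det\mu'(k^2)\,d\Omega(k)\ge
-\sum_j\av_{\Theta_j}D-C .
\end{equation}
The positive part of $\log\det\mu'$ is at most $\operatorname{tr}\mu'$, whose
integral is bounded. Therefore (i) implies
\[
\sup_n\int_{J'}\log^-\det(\mu^{(n)})'\,dE=C(J')<\infty
\]
for every compact interval $J'\subset(\kappa_0^2,\kappa_2^2)$.

Take $J'$ with $J$ in its interior. Let $\varphi_\delta\ge0$ be a standard
mollifier. The function $\log^-\det$ is convex and decreasing on nonnegative
matrices. Hence, for small $\delta$,
\[
\int_J\log^-\det(\varphi_\delta*\mu^{(n)})\,dE\le C(J').
\]
The operators $-\Delta+V^{(n)}$ converge to $-\Delta+V$ in the strong resolvent
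sense. So $\varphi_\delta*\mu^{(n)}\to\varphi_\delta*\mu$ pointwise. Also
$\varphi_\delta*\mu\to\mu'$ a.e. as $\delta\to0$. Two applications of Fatou's
lemma give (\ref{szego}). $\blacksquare$

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\ge2$ and $V\in\mathcal K$. Then the a.c. spectrum of $-\Delta+V$ has
infinite multiplicity at almost every positive energy.
\end{theorem}

Proof. Fix $N$ and $\kappa_0<\kappa_1<\kappa_2$. Take distinct directions
$\theta_1^0,\dots,\theta_N^0$. The functions
$e^{\kappa_1\langle\theta_j^0,x\rangle}$ are linearly independent on $B_1$. So
there are real $f_i\in L^2(B_1)$ with
$\int f_ie^{\kappa_1\langle\theta_j^0,x\rangle}dx=\delta_{ij}$.

Let $\eps$ be so small that theorem \ref{neg} applies to $\kappa_0$, $\kappa_1$
and $\kappa_2$. If $\theta$ is $\eps$-good, then (\ref{negest}) gives
\[
\frac{A_{f_i}(\theta,i\kappa_1)}{a(\theta,\kappa_1)}
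=\int f_ie^{\kappa_1\langle\theta,x\rangle}dx+O(\sqrt\eps).
\]
Decrease $\eps$ and choose small caps about the points $\theta_j^0$, so that the
determinant in (ii) is at least $1/2$ for good $\theta_j$ in these caps. By lemma
\ref{most}, we can fix $R_0$ such that $\Theta(R_0)$ meets each cap in a set
$\Theta_j$ of positive measure.

Take $V^{(n)}=V^{R_0,n}$. Condition (ii) holds by construction. On $\Theta(R_0)$,
theorem \ref{neg} gives
\[
D^{(n)}=\Lambda^{(n)}(\theta,\kappa_1)-\tau_0\Lambda^{(n)}(\theta,\kappa_0)
-\tau_2\Lambda^{(n)}(\theta,\kappa_2)+O(\eps).
\]
Since $\tau_0/\kappa_0+\tau_2/\kappa_2=1/\kappa_1$, lemma \ref{linear} shows that
the right side is bounded in $L^2(\Theta(R_0))$. So (i) holds.

By theorem \ref{crit}, the operator with the potential $\lim_nV^{(n)}$ has a.c.
spectrum of multiplicity at least $N$ a.e. on $(\kappa_0^2,\kappa_2^2)$. This
potential differs from $V$ by a bounded function with compact support. By the
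trace class theory \cite{rs}, the two operators have unitarily equivalent a.c.
parts. Finally, $N$, $\kappa_0$ and $\kappa_2$ were arbitrary. $\blacksquare$

Remark. For $V\ge0$, we have $a\le1$, and (\ref{ident}) gives
$D\le C\Lambda(\cdot,\kappa_1)$, with $C=1$ since $\tau_0,\tau_2>0$. So theorem
\ref{crit} also recovers the known fact \cite{lns,survey} that the a.c. spectrum
covers $\R^+$ if $V$ is bounded, $V\ge0$ and $\int V(1+|x|)^{1-d}dx<\infty$.

\section{Applications}

Example 1. Let $d=2$ or $3$, and let $V$ be bounded and tend to zero. Assume that,
for some $\sigma\in[0,1]$,
\begin{equation}\label{scale}
\int_1^\infty r^\sigma\|V_r\|^2_{H^{1-\sigma}(\Sigma)}\,dr<\infty .
\end{equation}
Put $V_{1,r}=e^{\Delta_\omega/r}V_r$ and $V_2=V-V_1$. Both functions are bounded
and tend to zero. For $\lambda\ge0$ and $r\ge1$,
\[
(1+\lambda)e^{-2\lambda/r}+r(1-e^{-\lambda/r})^2\le Cr^\sigma(1+\lambda)^{1-\sigma}.
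\]
Therefore $V\in\mathcal K$, and theorem \ref{main} applies.

The case $\sigma=0$ has exactly Simon's weight. It includes
$V=q(|x|)Y(\omega)$ with any bounded $q\in L^2(\R^+)$ that tends to zero and any
bounded $Y\in H^1(\Sigma)$. Pearson's sparse potentials \cite{pearson}, taken
radial, show that in this case no extra factor tending to zero can be put in the
weight. By \cite{by}, the angular derivative cannot be dropped. The case
$\sigma=1$ assumes no regularity at all.\vspace{0.5cm}

Example 2. In the plane, the case $\sigma=1$ gives a statement identical to that
of Deift and Killip.

\begin{theorem}
For every real $V\in L^2(\R^2)$, the a.c. spectrum of $-\Delta+V$ has infinite
multiplicity at almost every positive energy.
\end{theorem}

Proof. Choose a positive bounded function $\delta(x)$ that tends to zero so slowly
that $\int V^2/\delta\,dx<\infty$. Let $\widetilde V=V1_{\{|V|>\delta\}}$. Then
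$V-\widetilde V\in\mathcal K$ and $\widetilde V\in L^1\cap L^2$. The operators
with potentials $V$ and $V-\widetilde V$ both have domain $H^2(\R^2)$. The
operator $|\widetilde V|^{1/2}(-\Delta+1)^{-1}$ is Hilbert--Schmidt. So the
difference of the two resolvents is trace class, and the a.c. parts are unitarily
equivalent. Now apply theorem \ref{main}. $\blacksquare$\vspace{0.5cm}

Example 3. The weights in (\ref{scale}) are optimal for the estimate
$\log a=-\Lambda+O(1)$. Let $d=2$, $\omega=e^{i\varphi}$ and
$\theta=e^{i\varphi_0}$. Fix a nonzero $\zeta\in C_0^\infty(1,2)$. Take large
integers $l_j$ with $l_{j+1}\ge2l_j$, put $r_j=l_j^2$, and consider
\[
V^{(n)}=\sum_{j\le n}\frac{\eps_j}{r_j}\,\zeta(r/r_j)\cos l_j\varphi,\qquad
0<\eps_j\le1 .
\]
For each $\sigma$, the $j$-th term contributes about $\eps_j^2$ to (\ref{scale}).

Let $g=\log m$ and $X_j=\int_{r_j<r<2r_j}\rho|\nabla g|^2$. Fix a nonzero odd
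$\zeta_1\in C_0^\infty(-1,1)$ that is nonnegative on $[0,1]$. Test (\ref{eqg})
against $z=\zeta(r/r_j)\zeta_1(l_j(\varphi-\varphi_0))$:
\[
\int\rho zV^{(n)}=-\int\rho\langle\nabla z,\nabla g\rangle
-\int\rho\langle b,\nabla z\rangle g+\int\rho z|\nabla g|^2 .
\]
The modulus of the left side is comparable to $\eps_j|\sin l_j\varphi_0|$. We have
$|\nabla z|\le Cr_j^{-1/2}$. The function $\langle b,\nabla z\rangle$ is
$O(1/r_j)$ and is odd in $\varphi-\varphi_0$. So lemma \ref{poinc} bounds the
right side by $C(X_j^{1/2}+X_j)$. By (\ref{ident}),
\[
\log a^{(n)}+\Lambda^{(n)}\ge c\sum_{j\le n}\eps_j^2\sin^2l_j\varphi_0 .
\]
If $\sum\eps_j^2=\infty$, this tends to infinity for a.e. $\varphi_0$. Take
$\eps_j=j^{-1/2}$ and let $l_j$ grow fast enough. Then the limiting potential
satisfies (\ref{scale}) with $r^\sigma$ replaced by any prescribed weight that is
$o(r^\sigma)$.

Remark. Example 3 concerns the Green's function only. We do not claim that the
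a.c. spectrum is absent there. We also do not decide whether $p=d-1$ can be
lowered for $d\ge4$, or whether the assumption that $V_1,V_2,Q$ tend to zero can
be removed from theorem \ref{main}.

\end{document}
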